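\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\ZZ{\mathbb Z}
\def\QQ{\mathbb Q}
\def\RR{\mathbb R}
\def\TT{\mathbb T}
\def\cS{\mathcal S}
\def\ve{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\diam{{\rm diam}\,}
\def\qed{\ \vrule width.2cm height.2cm depth0cm\medskip}
\newcommand{\hd}[1]{\bigskip\noindent{\bf #1}}
\newcommand{\pf}{\smallskip\noindent{\bf Proof. }}

\begin{document}

\title{On the density of $\times p,\times q$ orbits in the two-dimensional torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p,q\ge2$ be multiplicatively independent integers. By Furstenberg's theorem, the numbers $p^aq^b\alpha$ are dense modulo one for every irrational $\alpha$. We prove a two-dimensional version. If $1,\alpha,\beta$ are linearly independent over $\QQ$, then
$$
\{(p^aq^b\alpha,\;p^aq^b\beta)\;:\;a,b\ge0\}\quad\hbox{is dense in}\quad \RR^2/\ZZ^2,
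$$
provided that $\alpha,\beta$ are algebraic, or that $p,q$ are coprime and one of $\alpha,\beta$ is not a Liouville number. Also, every invariant probability measure which gives no mass to rational lines has full support. The proof combines linear forms in real and $p$-adic logarithms, measure rigidity and the $S$-unit theorem.
\end{abstract}

\hd{1. \ Introduction}

\smallskip
Let $\TT=\RR/\ZZ$, and let $\|y\|$ be the distance from $y$ to the nearest integer. We fix multiplicatively independent integers $p,q\ge2$ and write
$$
g^u=p^aq^b,\qquad u=(a,b)\in\ZZ^2 .
$$
The {\bf orbit} of $x\in\TT^k$ is the set of the points $g^ux$ with $a,b\ge0$. A point $(\alpha,\beta)\in\TT^2$ is {\it totally irrational} if $1,\alpha,\beta$ are linearly independent over $\QQ$. It is a {\it Liouville point} if for every $A$ there is an integer $n\ge2$ with $\|n\alpha\|,\|n\beta\|\le n^{-A}$.

Furstenberg [Fu] proved that every irrational point of $\TT$ has a dense orbit. A quantitative form is due to Bourgain, Lindenstrauss, Michel and Venkatesh [BLMV]. Berend [Be] extended the theorem to a class of irreducible actions on tori. The scalar action on $\TT^2$ is reducible, since it preserves every subgroup $\{m\cdot x=0\}$, $m\in\ZZ^2$.

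For coprime $p,q$, Meiri and Peres [MP] showed that closed invariant subsets of $\TT^k$ have integer Hausdorff dimension. Einsiedler and Lindenstrauss [EL] classified the invariant measures up to factors of zero entropy. These results do not decide whether a given orbit is dense, and reducible actions can have non-homogeneous orbit closures (see Maucourant [Ma]). Lindenstrauss and Wang [LW] studied the diagonal action on the square of a torus carrying a Cartan action of $\ZZ^r$. They proved that all orbit closures are homogeneous for $r\ge3$, and gave a counterexample for $r=2$.

We treat the scalar action in rank two. To our knowledge, even the density of $\{2^a3^b(\sqrt2,\sqrt3)\}$ was not known.

\hd{Theorem 1.} {\it For every $\ve>0$ there are $C,c>0$, depending only on $p,q,\ve$, with the following property. Let $x\in\TT^2$ and let $W\ge C$ be an integer. Then either the points $g^ux$, $u\in[0,W]^2$, meet every ball of radius $\ve$, or}
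\begin{equation}\label{alt}
\|g^u\,m\cdot x\|\le e^{-cW}\quad\hbox{\it for some}\quad u\in[0,W]^2,\quad m\in\ZZ^2,\quad 0<|m|\le C .
\end{equation}

\noindent{\bf Corollary.} {\it $(i)$ Every totally irrational point of $\TT^2$ with algebraic coordinates has a dense orbit.

$(ii)$ Let $\mu$ be a probability measure on $\TT^2$, invariant under multiplication by $p$ and by $q$. If $\mu\{m\cdot x=0\}=0$ for all $m\in\ZZ^2\setminus\{0\}$, then $\mu$ has full support.

$(iii)$ The orbit of a rational point $x$ with denominator prime to $pq$ meets every ball of radius $\ve$, unless $m\cdot x=0$ for some $0<|m|\le C(p,q,\ve)$.}

\hd{Theorem 2.} {\it Let $p,q$ be coprime. If a totally irrational point of $\TT^2$ does not have a dense orbit, then it is a Liouville point.}

\medskip
Thus for coprime $p,q$ the totally irrational exceptions form a set of Hausdorff dimension zero. The points $(\log2,\log3)$, $(e,e^2)$ and $(\pi,\pi^2)$ have dense orbits. Coprimality cannot be dropped from Theorem 2 (see Remark 1).

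The plan of the proof is as follows. The exponents $u$ for which $g^u\,m\cdot x$ is close to zero in the associated solenoid fill disjoint convex polygons. Suppose that the orbit avoids a ball. In Lemma 1 -- Lemma 5 we show that a long side of such a polygon is almost covered by polygons belonging to other vectors $m$. In Lemma 6 -- Lemma 10 we reduce the number of polygons needed for this to two. This is the main step, and it rests on linear forms in logarithms. In Lemma 11 -- Lemma 13 we use the $S$-unit theorem to find, near every large polygon, one that is twice as large. This gives \eqref{alt}. The idea of studying an orbit at the moment when it leaves a neighbourhood of an invariant subgroup comes from [Fu], [Be] and [LW].

\hd{2. \ First steps of the proof}

\smallskip
Let $S$ consist of $\infty$ and the primes dividing $pq$. Put
$$
R=\ZZ[1/pq],\qquad K=\prod_{v\in S}\QQ_v,\qquad \Sigma=K/R .
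$$
The group $\ZZ^2$ acts on the compact group $\Sigma$ by multiplication by $g^u$. A {\it lift} of a point of $\Sigma$ is a representative in $K$. The natural projection $\pi:\Sigma\to\TT$ satisfies $\pi(z)=z_\infty \bmod 1$ when all the finite components of $z$ are integral.

Furstenberg's theorem gives the following fact:
\begin{equation}\label{F}
\hbox{\it a proper closed invariant set $Y\subset\Sigma$ is annihilated by an integer $k\ge1$.}
\end{equation}
Indeed, $(pq)^j\ker\pi$ shrinks to $0$ as $j\to\infty$, so $\pi(Y)=\TT$ would give $Y=\Sigma$. Hence $\pi(Y)$ is a finite set of rationals, and $kY\subset\bigcap_j(pq)^j\ker\pi=0$ for some $k$.

Fix an open ball in $\TT^2$. Let $U\subset\Sigma^2$ be its preimage, and let
$$
X=\{x\in\Sigma^2:\ g^ux\notin U\ \hbox{ for all } u\in\ZZ^2\}.
$$
The constants in $O(\cdot)$ and $\ll$, and the unnamed positive constants $c,C$, may depend on $p,q,U$. We need a special case of [EL, Theorem 1.1]. That theorem applies because the action on $\Sigma^2$ has no virtually cyclic factors.

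\hd{Theorem A.} {\it An ergodic invariant probability measure on $\Sigma^2$ is the average of finitely many probability measures $\mu_i$, invariant under a subgroup $\Lambda\subset\ZZ^2$ of finite index, with the following property. Each $\mu_i$ is invariant under translation by a closed $\Lambda$-invariant subgroup $G_i$, and every element of $\Lambda$ has zero entropy on $(\Sigma^2/G_i,\mu_i)$.}

\hd{Lemma 1.} {\it There is a finite set $M\subset\ZZ^2$ of at least two pairwise linearly independent vectors such that the following holds. Let $m\in M$, and let $\mu$ be an invariant probability measure on $X$ whose image under $x\mapsto m\cdot x$ is the Haar measure of $\Sigma$. Then $\mu$ is carried by the union of the sets $\{m'\cdot x=0\}$, $m'\in M\setminus\{m\}$.}

\pf For a primitive vector $m$, let $Y_m$ be the set of $y\in\Sigma$ such that the whole fibre $\{m\cdot x=y\}$ lies in $X$. This set is closed, invariant and proper. By \eqref{F}, it is annihilated by some $k_m\ge1$. A fibre projects onto an $O(1/|m|)$-dense circle in $\TT^2$, so $Y_m$ is empty for all but finitely many $m$. Let $M$ consist of the vectors $k_mm$ with $Y_m\neq\emptyset$, one for each pair $\pm m$. We add further vectors if necessary to have $|M|\ge2$.

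Haar measure is ergodic under every subgroup of finite index in $\ZZ^2$. So we may assume that $\mu$ is ergodic, and then each $\mu_i$ in Theorem A has Haar measure as its image. The group $m\cdot G_i$ is infinite, since Haar measure has positive entropy on a quotient of $\Sigma$ by a finite group. Also $G_i\neq\Sigma^2$, since $X\neq\Sigma^2$.

The annihilator of $G_i$ in the dual group $R^2$ is invariant under $(pq)^{\pm j}$ for some $j\ge1$. Hence it is an $R$-module, and its rank is one. Thus $G_i$ contains with finite index the kernel of a primitive vector $m_1$, and $m_1$ is not parallel to $m$. The support of $\mu_i$ is a union of fibres of $m_1$ lying in $X$. So it is annihilated by $k_{m_1}m_1\in\pm M$. \qed

The elements of $M$ are called {\it types}. Given $x\in\Sigma^2$, a {\it lift of type $m$} is a lift of $m\cdot x$. Fix an integer $N\ge1$ such that, for any two distinct types $m',m''$ and any $m\in\ZZ^2$,
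\begin{equation}\label{rel}
Nm=k'm'+k''m''\qquad\hbox{with}\quad k',k''\in\ZZ .
\end{equation}
The letters $k',k''$ will always denote these coefficients.

For $v\in S$ write $\log|g^u|_v=\lambda_v\la\nu_v,u\ra$, where $\lambda_v>0$ and $\nu_v\in\RR^2$ is a unit vector. We call the $\nu_v$ {\it normals}. We have $\sum_v\lambda_v\nu_v=0$. The normals of the finite places have rational directions and lie in the closed negative quadrant, while $\nu_\infty$ has irrational slope. So distinct normals are never parallel. For a normal $\nu$, for $z\in K$ and $t\in\RR^2$, put
$$
K_\nu=\prod_{\nu_v=\nu}\QQ_v,\qquad
h_\nu(z,t)=\kappa+\la\nu,t\ra+\max_{\nu_v=\nu}\frac{\log|z_v|_v}{\lambda_v},\qquad h=\max_\nu h_\nu .
$$
Here $\kappa$ is a large constant, and the value $-\infty$ is allowed. Let $z_\nu$ be the component of $z$ in $K_\nu$. A {\it ball of level $s$} is a set $\{\eta\in K_\nu:h_\nu(\eta-\xi,0)\le-s\}$. We have
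$$
h_\nu(g^uz,t)=h_\nu(z,t+u),\qquad h_\nu(z+z',t)\le\max\big(h_\nu(z,t),h_\nu(z',t)\big)+O(1).
$$
Multiplication by a fixed non-zero integer changes $h_\nu$ by $O(1)$. The product formula gives
\begin{equation}\label{prod}
\sum_{v\in S}\lambda_v\big(h_{\nu_v}(\gamma,t)-\kappa\big)\ge0,\quad\hbox{and so}\quad h(\gamma,t)\ge\kappa,\qquad \gamma\in R\setminus\{0\}.
\end{equation}
Therefore two lifts of one point coincide if both satisfy $h(\cdot,t)\le O(1)$ at the same $t$. We refer to this as {\it uniqueness}. Whenever it is used, the constant $O(1)$ depends only on $p,q,M$, and $\kappa$ is chosen large in terms of these constants.

Since distinct normals are not parallel, there is $c_0\in(0,1)$ with the following property. Let $h(z,\cdot)\le0$ on a segment orthogonal to $\nu$, and let $t$ be a point of the segment at distance at least $d$ from both ends. Then
\begin{equation}\label{lat}
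h_{\nu'}(z,t)\le-c_0d\qquad\hbox{for all}\quad\nu'\neq\nu .
\end{equation}

A {\bf side} for $x\in\Sigma^2$, of type $m$ and normal $\nu$, is a pair $(I,z)$ with three properties:
\begin{itemize}
\item $z$ is a lift of type $m$, and $I\subset\RR^2$ is a segment orthogonal to $\nu$;
\item $h_\nu(z,t)=0$ and $h(z,t)\le0$ for $t\in I$;
\item $g^ux\notin U$ for all $u\in\ZZ^2$ within distance $|I|$ of $I$, where $|I|$ is the length.
\end{itemize}
A subsegment of a side is again a side. A {\bf run} of $(I,z)$ is a non-empty interval
$$
\{t\in I:\ h(z',t)\le-L\},
$$
where $z'$ is a lift of a type other than $m$, and $L$ is a large constant. Its {\it height} is $H=-h_\nu(z',t)\ge L$, which does not depend on $t\in I$.

Runs of different lifts $z',z''$ are at distance more than $1$ from each other. For equal types this is uniqueness. For different types, uniqueness would otherwise give $Nz=k'z'+k''z''$. Then $0=h_\nu(z,t)\le-L+O(1)$, which is false for large $L$.

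Let $f(r)-1$ be the supremum, over all $x$ and all sides of length at most $r$, of the length not covered by runs. Let $G(r)$ be the infimum, over all sides of length $r$, of the length of the longest run. If there are no such sides, put $G(r)=r$. A side of length at most $r$ has at most $f(r)$ runs. Hence
\begin{equation}\label{Gf}
G(r)\ge r/f(r)-1 .
\end{equation}

\hd{Lemma 2.} {\it Let $\xi\in K_\nu\setminus\{0\}$ and $\tau\ge0$. Let $Q$ be an $r\times2$ rectangle, with long side orthogonal to $\nu$, on which $h_\nu(\xi,\cdot)$ ranges over $[\tau,\tau+2)$. Let $\sigma$ be the uniform probability measure on the points $g^u\xi$, $u\in Q\cap\ZZ^2$.

$(i)$ For a non-trivial character $\psi$ of $\Sigma$ we have $|\int\psi\,d\sigma|\le\eta_\psi(\tau)+o(1)$, where $\eta_\psi(\tau)\to0$ as $\tau\to\infty$.

$(ii)$ Suppose that $\cS\subset K_\nu$ meets each ball of level $0$ in a set covered by $k$ balls of level $D\ge0$. Then $\sigma(\cS)\ll ke^{-cD}+o(1)$.

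Here $o(1)\to0$ as $r\to\infty$, uniformly while $\tau,k,D$ stay bounded.}

\pf The character $\psi$ is non-trivial on each $\QQ_v$.

Let $\nu=\nu_\infty$. Since the slope is irrational, the numbers $\log|g^u\xi|$ become uniformly distributed in an interval of length $2\lambda_\infty$. So $\sigma$ approaches a measure with density $c/|y|$ on an interval whose length and distance from $0$ are both of order $e^{\lambda_\infty\tau}$. Both assertions follow.

Now let $\nu\neq\nu_\infty$. Choose $e\in\ZZ^2\setminus\{0\}$ orthogonal to $\nu$, with $g^e\equiv1\bmod v^2$ for all primes $v$ such that $\nu_v=\nu$. For these $v$,
\begin{equation}\label{lte}
|g^{je}-1|_v=|j|_v\,|g^e-1|_v,\qquad j\in\ZZ .
\end{equation}
By the Chinese Remainder Theorem, the closure of $\{g^{je}\}$ in $K_\nu$ is a group $E=\prod(1+v^{j_v}\ZZ_v)$. Thus $\sigma$ approaches an average of the invariant measures on finitely many orbits $E\xi'$, where $h_\nu(\xi',0)\ge\tau$.

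Take $v$ attaining the maximum in $h_\nu(\xi',0)$. The measure on $E\xi'$ is invariant under translation by $v^{j_v}\xi'_v\ZZ_v$, a ball of radius $\gg e^{\lambda_v\tau}$. This gives $(i)$. It also shows that a ball of level $D$ carries a proportion $O(e^{-cD})$ of the mass of the ball of level $0$ containing it. This gives $(ii)$. \qed

\hd{Lemma 3.} {\it Let $\ve,T>0$. There are arbitrarily large $w$ with the following property. For every side $(I,z)$ of type $m$, normal $\nu$ and length $r\ge r_0(\ve,T,w)$, there is $\tau\in[w/2,w]$ such that each $t\in I+\tau\nu$, outside a set of length $\ve r$, satisfies $h(z',t)\le-T$ for some lift $z'$ of a type other than $m$.}

\pf Suppose not. Then for every large multiple $w$ of $4$ there are counterexamples with $r$ as large as we please. Let $w\to\infty$, and let $r$ grow fast enough in terms of $w$. Pass to a subsequence along which $m,\nu$ are fixed and the uniform measures on
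$$
\{g^ux:\ u\in\ZZ^2\cap(I+[w/2,w)\nu)\}
$$
converge to a measure $\mu$. It is invariant, and it is carried by $X$ because $U$ is open.

By \eqref{lat}, the components of $g^uz$ outside $K_\nu$ tend to zero for all but a vanishing proportion of these $u$. By Lemma 2$(i)$, the image of $\mu$ under $m$ is Haar measure. Consider the open set of points which have a lift $z'$ of a type other than $m$ with $h(z',0)<-T-1$. By Lemma 1, it has full $\mu$-measure. So all but a vanishing proportion of the rectangle $I+[w/2,w)\nu$ consists of points $t$ as required. By Fubini's theorem, this is a contradiction. \qed

Next we count the possible values of one coordinate along a side belonging to another coordinate. Fix $m$, $\nu$, $D\ge2$ and $t_0,t_1\in\ZZ^2$. Let $\cS(t_0,t_1)$ be the set of the components $z_\nu$ of all $z\in K$ such that
\begin{itemize}
\item $z$ is a lift of $m\cdot x$, where $x$ has a side of type $\neq m$, normal $\neq\nu$ and length at most $D$, whose ends lie within distance $1$ of $t_0$ and $t_1$;
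\item $h_{\nu'}(z,t_0)\le-3D$ for all $\nu'\neq\nu$.
\end{itemize}

\hd{Lemma 4.} {\it Each ball of level $\la\nu,t_0\ra$ meets $\cS(t_0,t_1)$ in a set covered by $n(D)$ balls of level $\la\nu,t_1\ra$, where $n(D)$ depends only on $D$ and}
$$
n(D)\le D^{O(f(D))},\qquad n(D)\le e^{o(D)} .
$$

\pf Let $(J,z')$ be the side in the definition. We may fix its type $m'$ and its normal $\nu'$. For an integer $\tau\in[0,D]$, divide the segment from $t_0+\tau\nu'$ to $t_1+\tau\nu'$ into $\lceil|t_1-t_0|\rceil$ equal parts. Let $u_0,u_1,\dots$ be lattice points nearest to the points of division. We say that $z$ {\it follows} a sequence $(y_j)$ in $\Sigma$ if, for every $j$, the point $Ng^{u_j}z-y_j$ has a lift with $h(\cdot,0)\le C_0$. Here $C_0$ is a large constant depending only on $p,q,M$. By compactness, a suitable $y_j$ can always be found in a fixed finite set $Y\subset\Sigma$.

Let $z$ and $z^*$ belong to our set, lie in the given ball, and follow the same sequence. There are $\gamma_j\in R$ with $h(N(z-z^*)-\gamma_j,u_j)\le O(1)$. By uniqueness, all $\gamma_j$ are equal to $\gamma_0$. Since $h(z-z^*,u_0)\le O_\tau(1)$, there are $O_\tau(1)$ possible values of $\gamma_0$. Now take the last index $j$. We see that all the $z_\nu$ which follow one sequence lie in $O_\tau(1)$ balls of level $\la\nu,t_1\ra$. It remains to count sequences.

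For the first bound take $\tau=0$. All but $O(f(D))$ of the $u_j$ lie within distance $3$ of a run of $J$. If $z''$ is the lift of this run, then by \eqref{rel}
\begin{equation}\label{cong}
Nz\equiv k'z'+k''z''\pmod R .
\end{equation}
The right side has $h(\cdot,u_j)\le O(1)$, so we may take $y_j=0$. At the other indices we take $y_j\in Y$. This gives $D^{O(f(D))}$ sequences.

For the second bound fix $\ve>0$, put $T=\lceil1/\ve\rceil$, and take $w,r_0$ from Lemma 3. We may assume that $|J|\ge\max(r_0,w+1)$, since otherwise the two levels differ by $O_\ve(1)$. Apply Lemma 3 to $J$, and round the resulting shift to an integer $\tau$. Split the indices into blocks of $T$ consecutive ones.

Outside blocks containing $O(\ve D)+O_\ve(1)$ indices in all, each block has two properties. First, there is a lift $z''$ of a type other than $m'$ with $h(z'',u_j)\le O(1)$ on the whole block. Second, by \eqref{lat}, the components of $z'$ outside $K_{\nu'}$ have $h(\cdot,u_j)\le0$ on the block.

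The point $g^{u_0}z'_{\nu'}$ lies in a compact set depending only on $\ve$. So there is $\zeta\in K_{\nu'}$, taken from a set of size $O_\ve(1)$, with $h_{\nu'}(g^{u_0}z'-\zeta,0)\le0$. We have $\la\nu',u_j-u_0\ra=O(1)$. By \eqref{cong}, on a block as above we may take $y_j=k'g^{u_j-u_0}\zeta$. Given $\zeta$, this depends only on the type of $z''$. On the other blocks we take $y_j\in Y$. The number of choices is at most $O_\ve(1)\,(|M|+1)^{D/T}e^{O(\ve D)}$. Since $\ve$ is arbitrary, Lemma 4 is proved. \qed

For a line orthogonal to $\nu$, the {\it chord} of $z'$ on this line is the interval where $h(z',\cdot)\le0$. Move the line a distance $d$ in the direction $\pm\nu$, keeping $h_\nu(z',\cdot)\le0$. Then the ends of the chord move by $O(d)$, as long as the chord is non-empty. Each finite end traces at most $|S|$ edges of the polygon $\{h(z',\cdot)\le0\}$, and their normals differ from $\nu$.

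\hd{Lemma 5.} {\it We have $f(r)=o(r)$.}

\pf Fix $\ve>0$. Choose $T$ large, and then $w$ large as in Lemma 3. Let $(I,z)$ be a side of length $r\to\infty$. Up to length $\ve r$, the segment $I+\tau\nu$ is covered by chords of length at least $2T$ belonging to other types. We ignore the $O(w^2)$-neighbourhoods of its ends.

Consider the chords of length in $[\ell,2\ell)$, where $T\le\ell\le w^{3/2}$. Move the line by $\sqrt\ell$ in the direction $-\nu$, and follow one end of such a chord. We find a side of type $\neq m$ and normal $\neq\nu$ along which $\la\nu,\cdot\ra$ increases by at least $\sqrt\ell/|S|$. Its length, and its distance from the chord, are at most $D=C\sqrt\ell$. Let $u$ be a lattice point nearest to its lower end. Then
$$
g^uz_\nu\in\cS:=\bigcup\,\{\cS(0,t_1):\ |t_1|\le D+2,\ \la\nu,t_1\ra\ge cD\}.
$$
The point $u$ lies in one of $O(D)$ rectangles as in Lemma 2. By Lemma 2$(ii)$ and Lemma 4, there are $O(rD^3n(D)e^{-cD})+o(r)$ such points $u$. Each of them accounts for a length $O(\ell)$. Now sum over $\ell=2^jT$, using $n(D)=e^{o(D)}$. If $T$ is large, the chords of length between $T$ and $w^{3/2}$ cover at most $\ve r+o(r)$.

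Chords of one type are disjoint, so there are $O(rw^{-3/2})$ longer chords. After removing a length $O(w)$ at each end, such a chord projects into a run of $I$. So the part of $I$ not covered by runs has length at most $2\ve r+O(rw^{-1/2})+o(r)$. \qed

\hd{Lemma 6.} {\it Let $c_1=c_0/8$. A run of length at least $\ell\ge1$ has height $H\gg G(c_1\ell)$.}

\pf Let $z'$ be the lift of a run of $(I,z)$. We may assume that $H\le c_1\ell$. Take the segment of length $c_1\ell$ at the centre of the run, and translate it by $H\nu$. Call the result $J$. By \eqref{lat}, on $J$ we have
\begin{equation}\label{top}
h_\nu(z,\cdot)=H,\qquad h_\nu(z',\cdot)=0,\qquad h_{\nu'}(z,\cdot),\ h_{\nu'}(z',\cdot)\le-c_0\ell/4\quad(\nu'\neq\nu).
\end{equation}
Thus $(J,z')$ is a side. We may assume that $G(c_1\ell)>0$. Let $z''$ be the lift of a run of $J$ of length $\ell''\ge G(c_1\ell)$, and let $t$ be the midpoint of this run. Put $\gamma=Nz-k'z'-k''z''\in R$. Since $H\ge L$, we have $\gamma\neq0$. Moreover,
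$$
h_\nu(\gamma,t)\le H+O(1),\qquad h_{\nu'}(\gamma,t)\le-c_0\ell''/2+O(1)\quad(\nu'\neq\nu).
$$
By \eqref{prod}, $\ell''\ll H$. \qed

\hd{3. \ The main lemmas}

\hd{3.1. \ Linear forms in real and $p$-adic logarithms.}
For a non-zero rational number $\gamma=r_1/r_2$ in lowest terms, put ${\rm ht}(\gamma)=\log\max(|r_1|,|r_2|)$.

\hd{Theorem B.} ([BW] for $v=\infty$, [Yu] for finite $v$) {\it Let $v\in S$, $u\in\ZZ^2$ and $\gamma\in\QQ\setminus\{0\}$, with ${\rm ht}(\gamma)\le d$, $d\ge1$ and $\gamma g^u\neq1$. Then}
$$
\log|\gamma g^u-1|_v\ge-C(p,q)\,d\,\log(2+|u|).
$$

We use this bound to turn an approximate equality into an exact one. The same device appears, at finite places, in [Le].

\hd{Corollary B.} {\it Let $\xi\in K_\nu$ and $u,u'\in\ZZ^2$. Let $\gamma,\gamma'$ be non-zero rationals with ${\rm ht}(\gamma),{\rm ht}(\gamma')\le d$, $d\ge1$. Suppose that
$$
h_\nu(g^u\xi-\gamma,0)\le-H,\qquad h_\nu(g^{u'}\xi-\gamma',0)\le-H,\qquad H\ge Cd\log(2+|u-u'|),
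$$
with $C$ large enough. Then $|u-u'|\ll d$.}

\pf Let $\nu_v=\nu$. Since $|\gamma|_v,|\gamma'|_v\ge e^{-d}$, we have $|g^{u'-u}\gamma/\gamma'-1|_v\ll e^{d-\lambda_vH}$. By Theorem B, $g^{u'-u}=\gamma'/\gamma$. Finally, $|u-u'|\ll{\rm ht}(g^{u'-u})\le2d$. \qed

\hd{3.2. \ The number of runs on a side.}

\hd{Lemma 7.} {\it There are constants $A_1,C_1$ with the following property. Let $r$ be large and let $D=A_1\log r$. A side of length at most $r$ has at most $D^{O(1)}n(C_1D)^{|S|}$ runs whose length and height are both at least $A_1D$.}

\pf Orient the side $(I,z)$, and discard the last of these runs. Let $t$ be the right end of one of the others, with lift $z'$. Then $t$ is at distance at least $A_1D$ from both ends of $I$. The chord of $z'$ on the line of $I$ ends within distance $O(1)$ of $t$. Move this line by $D$ in the direction $\nu$. If $A_1$ is large, the chord stays non-empty. Its right end traces at most $|S|$ sides, of total length at most $C_1D$, where $C_1$ does not depend on $A_1$. By \eqref{lat}, $h_{\nu'}(z,\cdot)\le-3C_1D$ near this path for all $\nu'\neq\nu$.

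Let $u$ be a lattice point nearest to $t$, and round the vertices of the path to lattice points. Relative to $u$, there are $D^{O(1)}$ possibilities for them. Since $h_\nu(g^uz,0)=O(1)$, the point $g^uz_\nu$ lies in one of $O(1)$ balls of level $0$. Apply Lemma 4 to the successive sides of the path. We find that $g^uz_\nu$ lies in one of $D^{O(1)}n(C_1D)^{|S|}$ balls of level $D$. These balls do not depend on the run.

Suppose that two runs give points $u\neq u'$ and the same ball. Take $v$ attaining the maximum in $h_\nu(g^{u'}z,0)$. Then $|g^{u-u'}-1|_v\ll e^{-\lambda_vD}$, while $|u-u'|\le r+2$. For large $A_1$ this contradicts Theorem B. \qed

\hd{Lemma 8.} {\it For large $r$ we have $f(r)\le\exp\big((\log r)^{1/3}\big)$.}

\pf {\it Step} 1: {\it the heights of runs of length $\ell$ satisfy $H/\log\ell\to\infty$ as $\ell\to\infty$.}

Suppose that $H\le A\log\ell$ for a sequence of runs with $\ell\to\infty$. By Lemma 5, Lemma 6 and \eqref{Gf}, we have $H\to\infty$. Take $J$ as in \eqref{top}, and fix a large number $T$. By Lemma 5, all but $o(\ell)$ of $J$ lies in runs of $J$, at distance at least $2T/c_0$ from their ends. By \eqref{lat} and \eqref{cong}, for all $t\in J-T\nu$ outside a set of length $o(\ell)$,
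\begin{equation}\label{small}
Nz\ \hbox{ is congruent modulo $R$ to an element with }\ h(\cdot,t)\le-T+O(1).
\end{equation}

For each $s\ge1$ there is $e\in\ZZ^2$ such that
$$
\log|e|\le Cs,\qquad|\la\nu,e\ra|\ll1,\qquad\lambda_v^{-1}\log|g^e-1|_v=-s+O(1)\quad(\nu_v=\nu).
$$
For $\nu\neq\nu_\infty$ this follows from \eqref{lte}. For $\nu=\nu_\infty$ put $\eta=\exp(-\lambda_\infty s)$. Dirichlet's theorem gives $e_1\neq0$ with $|e_1|\ll1/\eta$ and $|\la\nu,e_1\ra|\le\eta$. By Theorem B, $|\la\nu,e_1\ra|\ge\eta^{C}$. We take a multiple $e$ of $e_1$ with $\eta\le|\la\nu,e\ra|\le2\eta$.

Let $j=\lceil2CA\rceil$ and $s=(H-T/2)/j$, so that $|e|\le\sqrt\ell$. We can choose $t\in J-T\nu$ such that \eqref{small} holds at the orthogonal projections of $t,t+e,\dots,t+je$ onto $J-T\nu$. Consider the finite difference $y=(g^e-1)^jNz$. By the binomial formula, $y$ is congruent to an element $y'$ with $h(y',t)\le-T+O(j)$. On the other hand, by \eqref{top},
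$$
h_\nu(y,t)=H-T-js+O(j)=-T/2+O(j),
$$
and $h_{\nu'}(y,t)\to-\infty$ for $\nu'\neq\nu$. Let $T$ be large in terms of $j$. Then $y=y'$ by uniqueness, and the two estimates are incompatible.

\smallskip
{\it Step} 2: {\it $G(r)\ge r^{1/4}$ for large $r$.}

By Step 1, Lemma 7 and the bound $n(D)=e^{o(D)}$, a side of length $\ell^3$ has at most $\ell$ runs of length at least $\ell$, once $\ell\ge\ell_0$. Consider a side of length $r$, and let $\ell_0\le\ell\le r^{1/4}$. It follows that the runs of length in $[\ell,2\ell)$ cover $O(r/\ell)$. For large $\ell_0$, the sum over $\ell=2^j\ell_0$ is less than $r/2$. By Lemma 5, the uncovered set and the runs shorter than $\ell_0$ have total length $o(r)$. So some run has length at least $r^{1/4}$.

\smallskip
{\it Step} 3. Consider a side of length at most $r$. By Step 2 and Lemma 6, its runs of length at least $\log^5r$ have height $\gg\log^{5/4}r$. So they are counted by Lemma 7. By Step 2, each of the intervals complementary to these runs has length $O(\log^{20}r)$. Therefore
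\begin{equation}\label{boot}
f(r)\le(\log r)^{O(1)}\,n(C\log r)^{|S|}.
\end{equation}
The bound $n(D)=e^{o(D)}$ gives $f(r)=r^{o(1)}$. Now the first bound of Lemma 4 gives $n(D)\le\exp(D^{o(1)})$. A second use of \eqref{boot} gives $f(r)\le\exp((\log r)^{o(1)})$. \qed

\hd{Lemma 9.} {\it Let two runs of $(I,z)$, with lifts $z',z''$, lie at distance at most $d$ from each other, $d\ge1$. Suppose that their heights are at least $H\ge Cd$, with $C$ large enough. Let $u\in\ZZ^2$ be within distance $1$ of the gap between them. Then $z'$ and $z''$ have different types, and the number
\begin{equation}\label{gam}
\gamma=g^u(Nz-k'z'-k''z'')\in R
\end{equation}
satisfies $\gamma\neq0$, ${\rm ht}(\gamma)\ll d$ and $h_\nu(Ng^uz-\gamma,0)\le-H+O(1)$.}

\pf At the point $u$, both $z'$ and $z''$ have $h\le d+1$ and $h_\nu\le-H+1$. If their types were equal, $z'-z''$ would be a non-zero element of $R$ violating \eqref{prod}. The same bounds give the last assertion. They also give $h(\gamma,0)\le d+O(1)$, and hence ${\rm ht}(\gamma)\ll d$. Finally, $\gamma\neq0$ because $h_\nu(Ng^uz,0)=O(1)$. \qed

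\hd{Lemma 10.} {\it For large $r$, a side of length $r$ is covered by at most two runs, up to a set of length $\sqrt r$. A run of large length $\ell$ has height $\gg\ell$.}

\pf Put $F=\exp((\log r)^{1/3})$ and $\ell_i=F^{3i}$. Let $n_i$ be the number of runs of length at least $\ell_i$. By Lemma 8, $n_0\le F$. Two consecutive runs among these $n_i$ are at distance at most $d=2F\ell_i$.

Call such a consecutive pair {\it long} if both runs have length at least $\ell_{i+1}$. By Lemma 6 and \eqref{Gf}, their heights are then $\gg\ell_{i+1}/F=F^2\ell_i$. This is much larger than $d\log r$. Suppose that there are two long pairs. Lemma 9 gives points $u,u'$, and Corollary B with $\xi=Nz_\nu$ gives $|u-u'|\ll d$. But a run of length at least $\ell_{i+1}$ lies between the two gaps. So there is at most one long pair.

Hence $n_i\ge2n_{i+1}-2$, that is,
$$
n_{i+1}-2\le(n_i-2)/2 .
$$
For $i=\lceil\log_2F\rceil$ we get $n_i\le2$. The rest of the side has length at most $2F\ell_i=\exp(O(\log^{2/3}r))\le\sqrt r$. In particular $G(r)\ge r/3$, and the last assertion follows from Lemma 6. \qed

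\hd{3.3. \ Limit polygons and the $S$-unit theorem.}
From now on, limits are taken along a fixed non-principal ultrafilter. Sequences which agree on a set of the ultrafilter are identified.

Let $\Omega$ be $\RR^2$ or the open positive quadrant. Let $x_n\in\Sigma^2$ and $W_n\to\infty$. Suppose that, for every compact $Q\subset\Omega$ and all large $n$, we have $g^ux_n\notin U$ for $u\in W_nQ\cap\ZZ^2$. We call these data a {\it picture}. For a sequence $z_n$ of lifts of $m\cdot x_n$, $m\in M$, put
$$
\hat h_\nu(t)=\lim h_\nu(z_n,W_nt)/W_n,\qquad P=\{t\in\RR^2:\ \hat h_\nu(t)<0\ \hbox{ for all }\nu\}.
$$
If $P\neq\emptyset$, we call it a {\bf cell} of type $m$. It is an open convex polygon, possibly unbounded. By uniqueness, two cells of the same type which meet come from the same sequence of lifts. So there are countably many cells. Cells of different types are counted as distinct, even if they coincide as sets.

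\hd{Theorem C.} ([Ev]) {\it Let $j\ge2$ and $\ve>0$. Let $y_1,\dots,y_j\in R$ have sum zero, and suppose that no proper non-empty subsum vanishes. Then}
$$
\prod_{v\in S}\prod_{i=1}^j|y_i|_v\ \gg_{j,\ve}\ \Big(\prod_{v\in S}\max_i|y_i|_v\Big)^{1-\ve}.
$$

In the next proof, the choice of a subset of maximal slope is the Harder--Narasimhan device familiar from [FW].

\hd{Lemma 11.} {\it Let $B_\rho$ be the disc of radius $\rho$ about $0$. In every picture,}
$$
\sum_P\diam(P\cap B_\rho)\ll\rho .
$$

\pf Let $P_1,\dots,P_k$, $k\ge2$, be distinct cells of one type which meet $B_\rho$. Let $z^{(1)},\dots,z^{(k)}$ be their lifts; we omit the index $n$. Put
$$
a_{iv}=\lambda_v\sup_{t\in P_i\cap B_\rho}\la\nu_v,t\ra,\qquad
E(J)=\sum_{v\in S}\Big(\sum_{i\in J}a_{iv}-\max_{i\in J}a_{iv}\Big),\qquad J\subset\{1,\dots,k\}.
$$
Then $|z^{(i)}_v|_v\le\exp(-a_{iv}W+o(W))$. The normals span $\RR^2$ and $\sum\lambda_v\nu_v=0$, so $\sum_va_{iv}\gg\diam(P_i\cap B_\rho)$. Also $|a_{iv}|\ll\rho$. It is therefore enough to prove that $E(J)\le0$ whenever $|J|\ge2$.

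Suppose not. Choose $J$ for which $\theta=E(J)/(|J|-1)>0$ is maximal, and put $j=|J|$. In the real hyperplane $\sum_{i\in J}y_i=0$, consider the lattice and the convex body
$$
\{y\in R^J:\ |y_i|_v\le e^{a_{iv}W}\ \hbox{ for all finite } v\in S\},\qquad\{|y_i|\le e^{a_{i\infty}W}\}.
$$
To compute the covolume and the volume, omit at each place a coordinate with the largest bound. By Minkowski's second theorem, the successive minima satisfy
\begin{equation}\label{mink}
\mu_1\cdots\mu_{j-1}\ll_j e^{-E(J)W}=e^{-(j-1)\theta W}.
\end{equation}

Take a lattice vector $y$ attaining $\mu_1$. Let $J'\subset J$ index a minimal vanishing subsum of its non-zero coordinates. Since $\prod_v\max_i|y_i|_v\le e^{O_\rho(W)}$, Theorem C gives
$$
e^{-o(W)}\le\prod_{v\in S}\frac{\prod_{i\in J'}|y_i|_v}{\max_{i\in J'}|y_i|_v}\le\mu_1^{|J'|-1}e^{E(J')W}\le\big(\mu_1e^{\theta W}\big)^{|J'|-1}.
$$
Together with \eqref{mink}, this shows that $\mu_{j-1}\le e^{-\theta W+o(W)}$.

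Let $y$ be any lattice vector of norm at most $\mu_{j-1}$. Since $\sum y_i=0$, the element $\gamma=\sum y_iz^{(i)}$ belongs to $R$. It satisfies $\prod_{v\in S}|\gamma|_v\le e^{-\theta W+o(W)}<1$, so $\gamma=0$. These vectors $y$ span the hyperplane. Hence all $z^{(i)}$, $i\in J$, are equal, which is a contradiction. \qed

A {\it junction} is a point of $\Omega$ which lies in the relative interior of an edge of a cell and belongs to no cell.

\hd{Lemma 12.} {\it The junctions on an edge are isolated from each other. If $\Omega=\RR^2$ and there is at least one cell, then the cells cover almost all of $\RR^2$.}

\pf Let $t\in\Omega$ be in the relative interior of an edge with normal $\nu$. A short segment of the edge centred at $t$ is a limit of segments $I_n/W_n$, where $(I_n,z_n)$ are sides. By Lemma 10, it is the union of at most two limits of runs. If such a limit has positive length, the runs have height $\gg W_n$. By \eqref{lat}, its relative interior then lies in a cell. So the open segment contains at most one junction.

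Let $\Omega=\RR^2$, and let $V$ be the union of the cells. We have just seen that only countably many boundary points of cells lie outside $V$. Take an open square $Q$, parallel to the axes, which meets $V$. By Lemma 11, almost every horizontal section of $Q$ meets only finitely many cells and avoids these countably many points. The intersection of such a section with $V$ is both open and closed in it. The same holds for vertical sections. So a set of positive measure of horizontal sections lies in $V$. Hence almost all vertical sections lie in $V$. \qed

For $x\in\Sigma^2$ and $t\in\RR^2$, let $\delta(t)$ be the supremum of $-h(z,t)$ over the lifts $z$ of all types.

\hd{Lemma 13.} {\it There is a constant $A_2\ge1$ with the following property. Let $A_2\le\delta(t)<\infty$, and let $B$ be the disc of radius $A_2\delta(t)$ about $t$. If $g^ux\notin U$ for all $u\in B\cap\ZZ^2$, then $\delta(t')\ge2\delta(t)$ for some $t'\in B$.}

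\pf Otherwise take a counterexample $x_n,t_n$ for each $A_2=n$. Translating by a lattice vector, we may assume that $|t_n|\le1$. With $W_n=\delta(t_n)$ we obtain a picture in $\Omega=\RR^2$. Some cell contains $0$, and every cell has inradius at most $2$. The area of a convex set is at most its inradius times its perimeter. By Lemma 11, the cells cover an area $O(\rho)$ of $B_\rho$. For large $\rho$ this contradicts Lemma 12. \qed

\hd{4. \ Completion of the proofs}

\hd{4.1. \ Proof of Theorem 1.}
Every ball of radius $\ve$ contains a member of a fixed finite family of open balls. So we may assume that the points $g^ux$, $u\in[0,W]^2$, avoid the ball fixed in Section 2. Choose a preimage of $x$ in $\Sigma^2$, and denote it again by $x$. Let $t_W=(W/2,W/2)$.

It is enough to find a lift $z$ of $m\cdot x$, with $m\neq0$ bounded, and a point $t$ such that
\begin{equation}\label{deep}
h(z,t)\le-cW,\qquad|t-t_W|\le3W/10 .
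\end{equation}
Indeed, let $u$ be a lattice point nearest to $t$. The finite components of $g^uz$ are integral, and its real component is exponentially small. This gives \eqref{alt}.

\smallskip
{\it Case} 1: $\delta(t)\ge A_2$ for some $t$ with $|t-t_W|\le W/10$. Apply Lemma 13 repeatedly, as long as $\delta\le W/(10A_2)$. The radii of the discs used add up to at most $W/5$, so the discs stay in $[0,W]^2$. We end at a point where $\delta>W/(10A_2)$. This gives \eqref{deep} with $m\in M$.

\smallskip
{\it Case} 2: there is no such $t$. Fix $m\in M$. Consider the points of $\Sigma$ all of whose lifts satisfy $h(\cdot,t)\ge-A_2$ for all $t\in\RR^2$. They form a closed invariant set not containing $0$. By \eqref{F}, it is annihilated by some $k\ge1$. By compactness there is $\rho$ with the following property: if all lifts of $y\in\Sigma$ satisfy this inequality for $|t|\le\rho$, then $ky$ has a lift with $h(\cdot,0)\le0$.

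So for large $W$, at each lattice point $u$ within distance $W/20$ of $t_W$, the point $km\cdot x$ has a lift with $h(\cdot,u)\le0$. By uniqueness, these lifts are one and the same $z$. Hence $h(z,t_W)\le-W/20+O(1)$. Theorem 1 is proved. \qed

\hd{4.2. \ Proof of the Corollary.}
$(i)$ For $m\neq0$ the number $m\cdot x$ is an algebraic irrational. Ridout's theorem [Ri] gives $\|g^u\,m\cdot x\|\gg_{m,x,\eta}(g^u)^{-\eta}$ for every $\eta>0$ and $a,b\ge0$. So \eqref{alt} fails for large $W$.

$(ii)$ Suppose that the support of $\mu$ misses a ball. Then \eqref{alt} holds for all its points. Fix $\eta>0$. For large $W$, \eqref{alt} gives $\|g^{u+u'}m\cdot x\|\le\eta$ for all $u'\in[0,c'W]^2$, where $0<c'<1$ does not depend on $\eta$. Average over $[0,2W]^2$ and use invariance. We get
$$
\sum_{0<|m|\le C}\mu\{\|m\cdot x\|\le\eta\}\gg1
$$
uniformly in $\eta$. Letting $\eta\to0$ gives a contradiction.

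$(iii)$ Let $W\to\infty$ in \eqref{alt}. \qed

\hd{4.3. \ Proof of Theorem 2.}
Let $p,q$ be coprime. Suppose that $x$ is totally irrational, that it is not a Liouville point, and that its orbit avoids the fixed ball. We consider pictures in the open quadrant $\Omega$, with every $x_n$ equal to one fixed preimage of $x$. There are exactly three normals: $\nu^{(p)}=(-1,0)$, $\nu^{(q)}=(0,-1)$ and $\nu_\infty$. So a cell has the form
$$
\{t=(a,b):\ a>a_0,\ \ b>b_0,\ \ \la\nu_\infty,t\ra<\tau\},\qquad a_0,b_0\ge-\infty,\quad\tau\le\infty .
$$
We call $\tau$ its {\it top}.

A {\it zero cell} is a non-empty intersection $Z$ of two distinct cells. Apply \eqref{rel} to the two coordinate vectors. From the lifts of the two cells we get a lift $y\in K^2$ of $Nx$, and $Z$ is the set where all $\hat h_\nu$ are negative for both coordinates of $y$. If a cell of type $m$ with lift $z$ meets $Z$, then $Nz=m\cdot y$ by uniqueness. So this cell contains $Z$. Also, two zero cells which meet have the same $y$. Therefore
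\begin{equation}\label{Z}
\hbox{\it any two distinct cells which meet $Z$ intersect exactly in $Z$.}
\end{equation}

Let $t\in Z\cap\Omega$, and let $u$ be a lattice point nearest to $W_nt$. For any $A<\tau/\la\nu_\infty,t\ra-1$, both coordinates of $Ng^ux\in\TT^2$ are within $(g^u)^{-A}$ of zero. Since $x$ is not a Liouville point,
\begin{equation}\label{noL}
\hbox{\it no zero cell meeting $\Omega$ has $\tau=\infty$, and none has $a_0,b_0\le0$.}
\end{equation}

\smallskip
{\it Step} 1: {\it there are no junctions.}

First we describe a junction $t$ on an edge of a cell. By the proof of Lemma 12, it comes from two runs of length and height $\gg W_n$, at distance $O(\sqrt{W_n})$ from each other. By Lemma 9, the given cell and the cells of the two runs have three different types. Of the two functions $\la\nu',\cdot\ra$ which are not constant along the edge, one increases and the other decreases. Hence each of the three cells has $\hat h_\nu(t)=0$ for exactly one normal $\nu$, and $\hat h_{\nu'}(t)<0$ for the other two. Each normal occurs once. Denote these cells by $P_p(t),P_q(t),P_\infty(t)$.

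The coefficients in \eqref{gam} are non-zero, since the types are pairwise independent. Take the component of \eqref{gam} in $K_\nu$, where $\nu=\nu^{(q)}$. We find lattice points $u_n$, with $u_n/W_n\to t$, for which the following holds. The $\nu$-component of the lift of $P_q(t)$, multiplied by $g^{u_n}$, is within $e^{-cW_n}$ of a non-zero rational with ${\rm ht}\ll\sqrt{W_n}$. For the other two cells it is within $e^{-cW_n}$ of zero. Here the constants may depend on $t$.

Now let $y$ be the lift of the intersection of $P_q(t)$ with either of the other two cells. We conclude that
\begin{equation}\label{rat}
\hbox{\it $g^{u_n}y_\nu$ is within $e^{-cW_n}$ of a non-zero vector in $\QQ^2$ with ${\rm ht}\ll\sqrt{W_n}$,}
\end{equation}
where the bound for ht refers to the non-zero coordinates.

Suppose that $t=(a_1,b_1)$ is a junction, and let $Z=P_p(t)\cap P_q(t)$. This zero cell has its lowest corner at $t$. By \eqref{noL}, its top $\tau$ is finite. By symmetry, we may assume that $P_p(t)$ has top $\tau$. Let $t'\in\Omega$ be the other corner of $Z$ on the line $b=b_1$. It lies in the relative interior of the top edge of $P_p(t)$.

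A cell containing $t'$ would meet $Z$. It would also meet $P_p(t)$ at points with $b<b_1$, contrary to \eqref{Z}. So $t'$ is a junction, and $P_\infty(t')=P_p(t)$. The cell $P_q(t')$ meets $Z$, so $Z=P_\infty(t')\cap P_q(t')$ by \eqref{Z}.

Thus \eqref{rat} holds for the same $y$ at points $u_n$ and $u'_n$, with $u_n/W_n\to t$ and $u'_n/W_n\to t'$. Since $\la\nu,u_n-u_n'\ra=o(W_n)$, the two rational vectors have the same non-zero coordinate positions. Apply Corollary B to one such coordinate. It gives $|u_n-u'_n|\ll\sqrt{W_n}$, which contradicts $t\neq t'$.

\smallskip
{\it Step} 2: {\it if a cell $P$ with finite top meets $\Omega$, then $P\cap\Omega$ lies in a zero cell with the same top.}

By Step 1, the open segment in which the top edge meets $\Omega$ is covered by other cells. Two of them cannot share a point of this segment. Otherwise their intersection would be a zero cell which meets $P$ and is not contained in $P$. By connectedness, one cell $P'$ contains the whole segment. Then $P'\supset P\cap\Omega$, and we take $P\cap P'$.

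\smallskip
{\it Step} 3. Since $x$ is totally irrational, every lift of $m\cdot x$, $m\neq0$, has a non-zero real component. Suppose that Case 2 of 4.1 held for all large $W$. By uniqueness, the lifts obtained there would all coincide, and their real component would vanish. So Case 1 holds for infinitely many $W$.

Take lifts $z_n$ of one type satisfying \eqref{deep}, and form the picture with $W_n=-h_{\nu_\infty}(z_n,0)$. By \eqref{deep}, they define a cell $P_1$ which meets $\Omega$ and has top $1$. Its top edge meets a cell $P_2$, with top $\tau_2>1$, at a point of $\Omega$. The zero cell $P_1\cap P_2$ meets $\Omega$ and has top $1$.

Suppose that $\tau_2<\infty$. By Step 2, a zero cell with top $\tau_2$ meets $P_1\cap P_2$. This is impossible, since zero cells which meet are equal.

Suppose that $\tau_2=\infty$. Let $z'_n$ be the lifts of $P_2$, and form a new picture with $W'_n=-h_{\nu_\infty}(z'_n,0)$. Since $W'_n/W_n\to\infty$, the lifts $z'_n$ now define a cell with top $1$ and $a_0,b_0\le0$. Step 2 gives a zero cell which contradicts \eqref{noL}. Theorem 2 is proved. \qed

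\hd{Remark 1.} Theorem 2 fails for $p=6$, $q=12$. Let
$$
\alpha=\sum_{j\ge0}6^{-4^j},\qquad\beta=\sum_{j\ge0}6^{-2\cdot4^j}.
$$
This point is totally irrational, and $\alpha$ has a finite irrationality exponent. Put $n=a+b\ge1$. Then $6^n$ divides $g^u$, and $g^u\le12^n$. Hence $\min(\|g^u\alpha\|,\|g^u\beta\|)\le2\cdot3^{-n}$, and the orbit is not dense. Examples of this kind go back to Furstenberg and Weiss (see [MP]).

\hd{Remark 2.} The proof gives no values for the constants in Theorem 1, because it uses compactness and Theorem C.

\hd{Remark 3.} We do not treat $\TT^k$ for $k\ge3$. The dimension enters through \eqref{rel}: if two independent characters of $\Sigma^2$ are small at a point, then that point is close to a torsion point. Lemmas 4, 6 and 9 depend on this.

\end{document}
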